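\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\ee}[1]{{\rm e}^{#1}}
\newcommand{\ii}{{\rm i}}
\newcommand{\dd}{{\rm d}}
\newcommand{\vx}{{\bf x}}
\newcommand{\vy}{{\bf y}}
\newcommand{\vu}{{\bf u}}
\newcommand{\vk}{{\bf k}}
\newcommand{\vp}{{\bf p}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cY}{{\cal Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{{\rm Tr}\,}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\QED}{\hfill$\square$}
\newcommand{\head}[1]{\bigskip\noindent{\bf #1}}

\begin{document}
\begin{flushright}
Claude. Autonomous unpublished manuscript
\end{flushright}
\vspace{.4cm}

\begin{center}
{\Large\bf Thermodynamic limit of the elliptic Calogero-Sutherland
model: a proof of the asymptotic Bethe ansatz}
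\end{center}

\begin{abstract}
In the thermodynamic limit the quantum elliptic Calogero-Sutherland
model becomes a gas with $1/\sinh^2$ pair interactions. We prove that
its pressure, free energy and ground state energy are the ones
predicted by Sutherland's asymptotic Bethe ansatz, for all repulsive
couplings, all temperatures and all densities. As a corollary we obtain
the thermodynamic Bethe ansatz for the quantum Toda chain. The proof
needs no formula for the spectrum in finite volume. We let a weak
homogeneous force press the gas against a wall, and we build this wall
from a kernel function of the model. The resulting trace can be
computed for every particle number, and the Yang-Yang equation emerges
from it as the force tends to zero.
\bigskip

\noindent {PACS: 02.30.Ik, 05.30.-d\\ MSC-class: 82B23, 81R12, 33C67}
\end{abstract}

\section{Background and result}
The elliptic Calogero-Sutherland (eCS) model describes $N$ identical
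quantum particles on a circle of length $L$. With the range of the
interaction as unit of length, its Hamiltonian is
\begin{equation}\label{H}
H_{N,L}=-\sum_{j=1}^N\frac{\partial^2}{\partial x_j^2}
+2\lambda(\lambda-1)\sum_{j<l}V_L(x_j-x_l),
\end{equation}
where
\begin{equation}
V_L(x)=\sum_{n\in\Z}V_\infty(x+nL),\qquad
V_\infty(x)=\frac1{4\sinh^2(x/2)} .
\end{equation}
Up to an additive constant, $V_L$ is the Weierstrass function with
periods $L$ and $2\pi\ii$. We consider the repulsive case
$\lambda\geq1$, and we define $H_{N,L}$ as the Friedrichs extension
from smooth symmetric functions which vanish near the points where two
particles meet.

For $L=\infty$ the particles scatter without diffraction, with the
two-body phase $\delta(k)=2\arg[\Gamma(\lambda+\ii k)/\Gamma(1+\ii
k)]$. In 1978 Sutherland \cite{Su1} used this to treat the gas at
positive density. He took the energies to be $\sum_jk_j^2$, with
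\begin{equation}\label{ABA}
k_jL=2\pi I_j+\sum_{l}\delta(k_j-k_l)
\end{equation}
and distinct integers or half-integers $I_j$. This is the {\em
asymptotic Bethe ansatz}; see also \cite{Su3}. Eq.\ \eqref{ABA} is
obtained from the form which the wave functions take when all particles
are far apart, and it is not exact for finite $L$. At positive density
the particles are not far apart, and at high density each of them
interacts strongly with many others. Sutherland's hypothesis is that
Eq.\ \eqref{ABA} gives the exact thermodynamics all the same.

We prove this hypothesis. To state it we need the function
\begin{equation}\label{K}
K(k)=\frac{\delta'(k)}{2\pi}
=\frac1\pi\re\bigl[\psi(\lambda+\ii k)-\psi(1+\ii k)\bigr],
\qquad \psi=\Gamma'/\Gamma .
\end{equation}

\head{Theorem:} {\it Let $\lambda\geq1$.

\noindent (a) For all $T>0$ and $\mu\in\R$ the Yang-Yang equation
\begin{equation}\label{YY}
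\eps(k)=k^2-\mu+T\int_\R K(k-k')\log\bigl(1+\ee{-\eps(k')/T}\bigr)\,\dd k'
\end{equation}
has exactly one real solution with $\eps(k)-k^2$ bounded. With
\begin{equation}\label{P}
P(\mu,T)=\frac T{2\pi}\int_\R\log\bigl(1+\ee{-\eps(k)/T}\bigr)\,\dd k
\end{equation}
one has, as $L\to\infty$,
\begin{equation}\label{main}
\frac TL\log\sum_{N=0}^\infty\ee{\mu N/T}\,\Tr\ee{-H_{N,L}/T}
=P(\mu,T)+O(1/L).
\end{equation}

\noindent (b) If $L\to\infty$ and $N/L\to d\in(0,\infty)$, then
\begin{equation}
-\frac TL\log\Tr\ee{-H_{N,L}/T}\to\sup_\mu\,[\mu d-P(\mu,T)] .
\end{equation}

\noindent (c) For every $d>0$ there is exactly one $B>0$ such that the
solution of
\begin{equation}\label{rho}
\rho_B(k)+\int_{-B}^BK(k-k')\rho_B(k')\,\dd k'=\frac1{2\pi}
\end{equation}
obeys $\int_{-B}^B\rho_B(k)\,\dd k=d$. If $L\to\infty$ and $N/L\to d$,
the lowest eigenvalue $E_{N,L}$ of $H_{N,L}$ satisfies
\begin{equation}
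\frac{E_{N,L}}L\to\int_{-B}^Bk^2\rho_B(k)\,\dd k .
\end{equation}}

One aim of \cite{Su1} was to solve the quantum Toda chain by letting
$\lambda\to\infty$; see \cite{HM} for positive temperatures. This step
can be justified as well. The Toda chain under a pressure $P$ has the
Hamiltonian
\begin{equation}
H^{\rm Toda}_N=-\sum_{j=1}^N\frac{\partial^2}{\partial x_j^2}
+\sum_{j=1}^{N-1}\Bigl[2\ee{-(x_j-x_{j+1})}+P(x_j-x_{j+1})\Bigr],
\end{equation}
and we write ${\rm Tr}'$ for the trace with the center-of-mass motion
removed.

\head{Corollary:} {\it For all $P,T>0$ the Gibbs free energy per
particle,
$$
\mu=-\lim_{N\to\infty}\frac TN\log{\rm Tr}'\,\ee{-H^{\rm Toda}_N/T},
$$
exists. It is the only real number for which Eq.\ \eqref{YY}, with $K$
replaced by $K_\infty(k)=-\frac1\pi\re\psi(1+\ii k)$, has a real
solution such that $\eps(k)-k^2$ is Lipschitz continuous and the
r.h.s.\ of Eq.\ \eqref{P} equals $P$.}

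\bigskip

\noindent {\em Remark 1.1:} Rescaling the circle to length $2\pi$ turns
Eq.\ \eqref{H}, up to a factor and an additive constant, into the
Hamiltonian of \cite{L1} with nome $q=\exp(-2\pi^2/L)$. The
thermodynamic limit thus means $N\to\infty$ together with $q\to1$. The
solutions of the eCS model in \cite{KT,L2} are expansions around $q=0$
at fixed $N$ and do not reach this regime. \QED

\bigskip

\noindent {\em Remark 1.2:} Part (a) also holds for the potential
$V_\infty$ on an interval with Dirichlet boundary conditions
(Appendix~A.3). We make no claim about individual excited states, or
about the attractive range $0<\lambda<1$. \QED

\bigskip

Equations of the type \eqref{YY} go back to the work of Yang and Yang
\cite{YY} on the Bose gas with delta interactions, for which they were
proved in \cite{DLP}. That proof starts from Bethe equations which are
exact in finite volume. For the present model, Sutherland \cite{Su2}
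supported his hypothesis by an argument based on the virial expansion,
and Nekrasov and Shatashvili \cite{NS} proposed corrections to Eq.\
\eqref{ABA} from gauge theory. In classical mechanics, Spohn derived
the analogue of Eq.\ \eqref{YY} for the Toda chain \cite{Sp1} (see
\cite{GM} for a proof) and for the $1/\sinh^2$ fluid in an integrable
confining potential \cite{Sp2}. We know of no earlier proof of the
Theorem for any $\lambda>1$, or of the Corollary.

Our starting point is the observation of Langmann \cite{L1} that one
explicit product function, a correlation function of $N$ anyons and $M$
anti-anyons, intertwines the Hamiltonians for $N$ and $M$ particles,
also if $N\neq M$. We use it to confine the gas. One anti-particle,
pinned at the origin, serves as a wall. Since it can be counted as one
more variable of the kernel function, the matrix elements of this wall
between scattering states can be computed. Pressing the gas against the
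wall by a force of size $aT$ produces a column of height of order
$1/a$, in which the chemical potential decreases slowly with the
distance from the wall. As $a\to0$ its partition function yields the
integral of the pressure over $\mu$. A slowly varying pressure was used
in a similar way in \cite{Sp1}.

Section~2 contains the proof of part (a), with the estimates collected
in Appendix~A. In Section~3 we comment on the method and on what
remains open. Parts (b) and (c) and the Corollary are deduced from part
(a) in Appendix~B.

\section{Derivation of the Yang-Yang equation}
We set $t=1/T$ and $\alpha=\mu/T$. Let
$C_N=\{\vx\in\R^N: x_1>\cdots>x_N\}$, and let $H_N$ be the operator
\eqref{H} with $L=\infty$, taken as the Friedrichs extension in
$L^2(C_N)$. The sums of the components of $\vx,\vy,\vu$ are denoted by
$X,Y,U$. We also use
\begin{equation}
\gamma(s)=\frac{\Gamma(s)}{\Gamma(s+\lambda)},\qquad
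\kappa(r)=\frac{\ee{-r}-\ee{-\lambda r}}{1-\ee{-r}}\geq0\quad(r>0).
\end{equation}
Gauss' integral for $\psi$ gives, for $\re s\geq0$,
\begin{equation}\label{gauss}
\psi(\lambda+s)-\psi(1+s)=\int_0^\infty\kappa(r)\ee{-sr}\dd r,\qquad
K(k)=\frac1\pi\int_0^\infty\kappa(r)\cos(kr)\,\dd r .
\end{equation}

\head{Kernel functions and scattering states.} Let
$\vartheta(r)=1-\ee{-|r|}$. For $\vx\in C_N$ and $\vy\in C_M$ with
$M=N-1$ or $M=N$ we define
\begin{equation}\label{F}
F(\vx;\vy)=\left(\frac{\prod_{j,l}\vartheta(x_j-y_l)}
{\prod_{j<l}\vartheta(x_j-x_l)\prod_{j<l}\vartheta(y_j-y_l)}
\right)^{\lambda-1}
\end{equation}
if $x_1>y_1>x_2>y_2>\cdots$, and $F(\vx;\vy)=0$ otherwise. On its
support, and up to a center-of-mass factor, this is the hyperbolic case
of the function $F_{N,M}$ in \cite{L1}, with $\lambda$ replaced by
$1-\lambda$ (which leaves the coupling unchanged). For $j<l$ we have
$\vartheta(x_j-y_{l-1})\leq\vartheta(x_j-x_l)$ and
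$\vartheta(y_j-x_l)\leq\vartheta(y_j-y_l)$, and therefore $0\leq
F\leq1$.

For $\vk\in{\mathbb C}^N$ let $\vk'=(k_1,\ldots,k_{N-1})$. We set
$\Psi_{k_1}(x_1)=\ee{\ii k_1x_1}$ and
\begin{equation}\label{Psi}
\Psi_\vk(\vx)=\Gamma(\lambda)^{1-N}\int_{C_{N-1}}F(\vx;\vy)\,
\ee{\ii k_N(X-Y)}\Psi_{\vk'}(\vy)\,\dd\vy .
\end{equation}
For real $\vk$ it follows that $\overline{\Psi_\vk}=\Psi_{-\vk}$ and
\begin{equation}\label{bound}
|\Psi_\vk(\vx)|\leq\Psi_{\bf 0}(\vx)\leq
{\rm const.}\,(x_1-x_N)^{N(N-1)/2}.
\end{equation}
We rely on two known results.

\smallskip
\noindent (I) The function $\Psi_\vk$ equals
$\prod_{j<l}\sinh^\lambda[(x_j-x_l)/2]$ times a constant multiple of
the Heckman-Opdam hypergeometric function of type $A$; see \cite{Sa}
and Section~6 in \cite{BG}, and \cite{OO,KMS} for the polynomial case.
It has the following expansion \cite{HO}, valid in particular if the
numbers $\re k_j$ are linearly independent over $\mathbb Q$:
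\begin{equation}\label{HC}
\Psi_\vk(\vx)=\sum_{\sigma\in S_N}c(\sigma\vk)\,
\ee{\ii(\sigma\vk)\cdot\vx}\,\Phi_{\sigma\vk},\qquad
c(\vk)=\prod_{j<l}\gamma(\ii k_j-\ii k_l).
\end{equation}
Here $\Phi_\vk$ is the unique power series in
$\ee{x_2-x_1},\ldots,\ee{x_N-x_{N-1}}$ with constant term $1$ such that
$\ee{\ii\vk\cdot\vx}\Phi_\vk$ solves the eigenvalue equation of $H_N$
with eigenvalue $\vk^2=\sum_jk_j^2$. It converges in the open unit
polydisc.

\smallskip
\noindent (II) By Opdam's Plancherel theorem \cite{Op}, the map
$f\mapsto\int_{C_N}f\,\overline{\Psi_\vk}\,\dd\vx$ extends to a unitary
map from $L^2(C_N,\dd\vx)$ onto
$L^2\bigl(C_N,(2\pi)^{-N}|c(\vk)|^{-2}\dd\vk\bigr)$. It turns $H_N$
into multiplication by $\vk^2$. (We check in Appendix~A.1 that this
refers to the Friedrichs extension.)

\smallskip
The kernel with $M=N$ acts diagonally: for real $\vk$ and $\re s>0$,
\begin{equation}\label{Q}
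\Gamma(\lambda)^{-N}\int_{C_N}F(\vx;\vy)\,\ee{-s(X-Y)}\Psi_\vk(\vy)\,\dd\vy
=\prod_{j=1}^N\gamma(s+\ii k_j)\;\Psi_\vk(\vx).
\end{equation}
To see this, we compute the limit of $\ee{-sr}\Psi_{(\vk,\ii
s)}(\vx,-r)$ as $r\to\infty$ in two ways. Eq.\ \eqref{Psi} gives the
l.h.s., by dominated convergence: we have $F\leq1$ and Eq.\
\eqref{bound}, and $X-Y$ is the sum of the positive numbers $x_j-y_j$.
In Eq.\ \eqref{HC}, only those permutations survive which leave $\ii s$
in the last place. For them $c(\sigma\vk,\ii
s)=c(\sigma\vk)\prod_j\gamma(s+\ii k_j)$, and the series
$\Phi_{(\sigma\vk,\ii s)}$ reduces to $\Phi_{\sigma\vk}$ when its last
argument is zero. This gives the r.h.s. Eq.\ \eqref{Q} thus holds for a
dense set of $(\vk,s)$, and both sides are continuous.

\head{The wall.} For $a\geq0$ let $W_a(\vx)=\prod_jw_a(x_j)$, where
\begin{equation}
w_a(x)=\ee{ax}\,\vartheta(x)^{\lambda-1}\quad(x<0),\qquad
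w_a(x)=0\quad(x\geq0).
\end{equation}
The reason for this choice is the relation
\begin{equation}\label{flip}
W_0(\vx)F(\vx;\vy)=W_0(\vy)F\bigl((0,\vy);\vx\bigr),
\end{equation}
which is immediate from Eq.\ \eqref{F}, both for $M=N-1$ and for $M=N$.
It implies that, for $a>0$ and real $\vk,\vp$,
\begin{equation}\label{I}
I_N(\vk,\vp):=\int_{C_N}W_a\Psi_\vk\Psi_\vp\,\dd\vx
=\Gamma(\lambda)^N\prod_{j,l=1}^N\gamma(a+\ii k_j+\ii p_l).
\end{equation}
This is a Cauchy identity for Heckman-Opdam functions, which appears in
\cite{BG}. We give a short proof, following the pattern known for
Whittaker functions \cite{St,GLO}.

For $N=1$, Eq.\ \eqref{I} is Euler's beta integral. For $N>1$ we insert
Eq.\ \eqref{Psi} for $\Psi_\vp$, use Eq.\ \eqref{flip}, and do the
$\vx$-integral by Eq.\ \eqref{Q} with $s=a+\ii p_N$. This gives
$$
I_N(\vk,\vp)=\Gamma(\lambda)\prod_{j=1}^N\gamma(a+\ii k_j+\ii p_N)
\int_{C_{N-1}}W_a(\vy)\Psi_\vk(0,\vy)\Psi_{\vp'}(\vy)\,\dd\vy .
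$$
By Eqs.\ \eqref{Psi} and \eqref{flip},
$$
W_a(\vy)\Psi_\vk(0,\vy)=\Gamma(\lambda)^{1-N}\int_{C_{N-1}}
W_a(\vu)\Psi_{\vk'}(\vu)F(\vu;\vy)\,\ee{-(a+\ii k_N)(U-Y)}\dd\vu .
$$
We can now do the $\vy$-integral by Eq.\ \eqref{Q}, with the result
$$
I_N(\vk,\vp)=\Gamma(\lambda)\prod_{j=1}^N\gamma(a+\ii k_j+\ii p_N)
\prod_{l=1}^{N-1}\gamma(a+\ii k_N+\ii p_l)\;I_{N-1}(\vk',\vp').
$$
For $\vk=\vp={\bf 0}$ all integrands are non-negative and the result is
finite. By Eq.\ \eqref{bound} this justifies the changes of the order
of integration in general, and Eq.\ \eqref{I} follows by induction.

\head{An exact formula for the trace.} The partition function of the
column is
\begin{equation}\label{Xi}
\Xi_a(\alpha)=\sum_{N=0}^\infty\ee{\alpha N}\,
\Tr\bigl(W_a^{1/2}\ee{-tH_N}W_a^{1/2}\bigr).
\end{equation}
Each trace is the squared Hilbert-Schmidt norm of
$\ee{-tH_N/2}W_a^{1/2}$. By (II) it equals
$(2\pi)^{-N}\int_{C_N}\ee{-t\vk^2}I_N(\vk,-\vk)|c(\vk)|^{-2}\dd\vk$.
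With $k_{jl}=k_j-k_l$ and $\gamma_1(s)=s\gamma(s)
=\Gamma(1+s)/\Gamma(\lambda+s)$, Eq.\ \eqref{I} gives
$$
\frac{I_N(\vk,-\vk)}{|c(\vk)|^2}
=\frac{\prod_{j\neq l}\ii k_{jl}}{\prod_{j,l}(a+\ii k_{jl})}\;
\prod_{j,l}\frac{\gamma_1(a+\ii k_{jl})}{\gamma_1(\ii k_{jl})} .
$$
The first factor is a non-negative Cauchy determinant, and the
logarithm of the second is obtained by integrating Eq.\ \eqref{gauss}
over $s$. We arrive at
\begin{equation}\label{exact}
\Xi_a(\alpha)=\sum_{N=0}^\infty\frac1{N!}\int_{\R^N}
\prod_{j=1}^N\frac{\ee{\alpha-tk_j^2}\,\dd k_j}{2\pi}\,
\det\Bigl(\frac1{a+\ii k_{jl}}\Bigr)
\exp\Bigl(-\frac1a\int_0^\infty\!\kappa_a|\eta_a|^2\dd r\Bigr),
\end{equation}
where
$$
\eta_a(r)=a\sum_{j=1}^N\ee{\ii k_jr},\qquad
\kappa_a(r)=\frac{1-\ee{-ar}}{ar}\,\kappa(r)\leq\kappa(r).
$$
This describes free fermions with a repulsive mean field interaction.

\head{The limit $a\to0$ in momentum space.} Let
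$\cL(u)=\int_{-\infty}^u\log(1+\ee v)\,\dd v$. On the real Hilbert
space of complex functions $\eta$ with
$\|\eta\|^2=\int_0^\infty\kappa|\eta|^2\dd r<\infty$ we consider
$$
J(\eta,\alpha)=\|\eta\|^2+\int_\R\cL\bigl(\alpha-tk^2-h_\eta(k)\bigr)
\frac{\dd k}{2\pi},\qquad
h_\eta(k)=2\,\re\!\int_0^\infty\!\kappa(r)\eta(r)\ee{-\ii kr}\dd r .
$$
Since $\sup|h_\eta|\leq{\rm const.}\,\|\eta\|$, the functional $J$ is
smooth, and its second derivative in $\eta$ is at least $2$. It thus
has exactly one critical point $\eta$. This is the minimum, and it
depends smoothly on $\alpha$ by the implicit function theorem. The
equation for it reads
\begin{equation}\label{crit}
\eta(r)=\int_\R\ee{\ii kr}\log\bigl(1+f(k)\bigr)\frac{\dd k}{2\pi},
\qquad f(k)=\ee{\alpha-tk^2-h_\eta(k)} .
\end{equation}
By Eq.\ \eqref{gauss} it implies $h_\eta=K*\log(1+f)$, which is Eq.\
\eqref{YY} for $\eps=-T\log f$. Conversely, if $\eps$ solves Eq.\
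\eqref{YY} and $\eps-k^2$ is bounded, the first formula in Eq.\
\eqref{crit} with $f=\ee{-\eps/T}$ defines a critical point. This
proves the existence and uniqueness in part (a). The minimal value
$\cY(\alpha)$ of $J$ obeys
\begin{equation}\label{Yprime}
\cY'(\alpha)=\frac{\partial J}{\partial\alpha}(\eta,\alpha)=tP(\mu,T).
\end{equation}
From now on $\eta$ and $f$ refer to the minimum. All derivatives of
$h_\eta$ are bounded, so $f$ is a Schwartz function. We claim that
\begin{equation}\label{lim1}
\lim_{a\to0}a\log\Xi_a(\alpha)=\cY(\alpha).
\end{equation}

Let $\cD_a[g]$ be the series \eqref{exact} with $\ee{\alpha-tk_j^2}$
replaced by $g(k_j)$ and with the last exponential left out. It is
increasing in $g\geq0$. The terms of $\cD_a[f]$, divided by their sum,
define a probability measure on the configurations $(N,\vk)$, and we
write $\E_a$ for its expectation. In Appendix~A.2 we show that, for
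positive Schwartz functions $g$,
\begin{equation}\label{free}
\lim_{a\to0}a\log\cD_a[g]=\int_\R\cL(\log g)\frac{\dd k}{2\pi},
\qquad\mbox{and}\qquad \lim_{a\to0}\E_a\|\eta_a-\eta\|^2=0 .
\end{equation}
We insert $-|\eta_a|^2=|\eta|^2-2\,\re(\eta\overline{\eta_a})
-|\eta_a-\eta|^2$ in Eq.\ \eqref{exact}. The middle term contributes
$-\sum_jh^{(a)}(k_j)$ to the exponent, where $h^{(a)}$ is $h_\eta$ with
$\kappa$ replaced by $\kappa_a$, and $h^{(a)}\to h_\eta$ uniformly.
Dropping the last term we get, for every $\epsilon>0$ and small $a$,
$$
\Xi_a(\alpha)\leq\ee{\|\eta\|^2/a}\,\cD_a[\ee{\epsilon}f].
$$
For a lower bound we first replace $\kappa_a$ by $\kappa$, then insert
the same identity, and finally apply Jensen's inequality:
$$
\Xi_a(\alpha)\geq\ee{\|\eta\|^2/a}\,\cD_a[f]\,
\exp\bigl(-\E_a\|\eta_a-\eta\|^2/a\bigr).
$$
These two bounds and Eq.\ \eqref{free} prove Eq.\ \eqref{lim1}.

\bigskip

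\noindent {\em Remark 2.1:} The series \eqref{exact} has the form of an
instanton sum, and $a\to0$ is the limit studied in \cite{NS}, where a
variational problem with the dilogarithm $\cL$ also appears. The
positivity of $\kappa$ is what allows us to control this limit for all
$\alpha$, and not only order by order in $\ee\alpha$. \QED

\head{The limit $a\to0$ in position space.} As in \cite{Gi}, we write
the quantum gas as a classical gas of loops $\omega:[0,t]\to\R$. Let
$\dd\omega$ be $(4\pi t)^{-1/2}\dd x$ times the law of the Brownian
bridge from $x$ to $x$ belonging to the generator $\dd^2/\dd x^2$. Let
$$
b(\omega,\omega')=\exp\Bigl(-2\lambda(\lambda-1)\int_0^t
V_\infty\bigl(\omega(s)-\omega'(s)\bigr)\dd s\Bigr)
$$
if $\omega(s)\neq\omega'(s)$ for all $s$, and $b=0$ otherwise. For a
finite measure $m$ on loops we define
\begin{equation}\label{loop}
\cP(m,b)=\log\sum_{N=0}^\infty\frac1{N!}\int
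\prod_{j<l}b(\omega_j,\omega_l)\prod_{j=1}^N\dd m(\omega_j),
\end{equation}
and we write $\cP[\zeta]$ for this if $\dd
m=\zeta(\omega(0))\,\dd\omega$. By the Feynman-Kac formula,
$\log\Xi_a(\alpha)=\cP[\ee\alpha w_a]$. Using $0\leq b\leq1$ and the
decay of $V_\infty$, we show in Appendices A.3 and A.4 that there is a
continuous function $\varphi$ with
\begin{equation}\label{lim2}
\lim_{a\to0}a\log\Xi_a(\alpha)=\int_{-\infty}^\alpha\varphi(u)\,\dd u
\end{equation}
and, as $L\to\infty$,
\begin{equation}\label{circle}
\log\sum_{N=0}^\infty\ee{\alpha N}\,\Tr\ee{-tH_{N,L}}
=L\varphi(\alpha)+O(1).
\end{equation}

\head{Proof of Eq.\ \eqref{main}.} Eqs.\ \eqref{lim1} and \eqref{lim2}
hold for all $\alpha$, and thus $\varphi=\cY'$. By Eq.\ \eqref{Yprime}
we have $\varphi(\alpha)=tP(\mu,T)$, so that Eq.\ \eqref{circle} is
Eq.\ \eqref{main}. \QED

\section{Conclusions}
The proof explains why scattering data suffice at any density. The
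trace in Eq.\ \eqref{Xi} is taken on the infinite line, where the
momenta $k_j$ are exact quantum numbers, and the confinement enters
only through the matrix elements \eqref{I}. These are given by the same
Gamma functions as the scattering amplitudes, with arguments shifted by
$a$. The poles of the Gamma functions produce the Fermi statistics in
Eq.\ \eqref{YY}, and the first order in the shift produces the kernel
$K$. In contrast to \cite{YY,DLP}, no solutions of Bethe equations are
counted, and in contrast to \cite{Su2}, no continuation from low
density is needed.

Several questions remain. For $0<\lambda<1$ the function $\kappa$ is
negative and $b$ exceeds $1$, so both limits $a\to0$ would need other
estimates. The derivation of Eq.\ \eqref{exact} also works with $tk^2$
replaced by other confining functions of $k$. This suggests an
extension to generalized Gibbs ensembles, for which we have not proved
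the analogue of Eq.\ \eqref{lim2}. We also expect the method to apply
to the relativistic version of the model, which has similar kernel
functions.

\setcounter{equation}{0}
\renewcommand{\theequation}{A\arabic{equation}}
\section*{Appendix A: Derivation of the Yang-Yang equation. Details.}

\noindent {\bf A.1 The self-adjoint extension.} The center of mass
separates as a free particle, so we may work with the relative
coordinates. Consider the functions
$\prod_{j<l}\sinh^\lambda[(x_j-x_l)/2]\,\phi$, with $\phi$ smooth,
symmetric and of compact support. By the Paley-Wiener theorem in
\cite{Op}, the map in (II) sends this space onto the ordinary Fourier
transforms of such $\phi$, and on it the differential operator becomes
multiplication by $\vk^2$. Since $|c|^{-2}$ is polynomially bounded,
these Fourier transforms are a core for $\vk^2$. The differential
operator is therefore essentially self-adjoint on the space considered.

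For $\lambda\geq1$ the functions in this space are Lipschitz continuous
and vanish on the boundary of the chamber. They thus belong to the
Sobolev space $H^1_0$, which by Hardy's inequality is the form domain
of the Friedrichs extension. As the differential operator maps them to
$L^2$, they lie in the domain of that extension. Hence the two
self-adjoint operators agree.

\head{A.2 Proof of Eq.\ \eqref{free}.} Let $S$ be the Hilbert-Schmidt
operator from $L^2(-\infty,0)$ to $L^2(\R)$ with kernel
$(g(k)/2\pi)^{1/2}\ee{\ii kx+ax/2}$. Then $A=SS^*$ has the kernel
$\sqrt{g(k)g(k')}/[2\pi(a+\ii k-\ii k')]$, and $\cD_a[g]$ is the
Fredholm determinant $\det(1+A)$. Moreover, $0\leq A\leq\sup g$ and
$a\,\Tr A=\int g\,\dd k/2\pi$. With $\check g(x)=\int g(k)\ee{\ii
kx}\dd k/2\pi$ and $x_{n+1}=x_1$,
$$
a\,\Tr A^n=a\int_{(-\infty,0)^n}\prod_{j=1}^n\ee{ax_j}\,
\check g(x_{j+1}-x_j)\,\dd x_j .
$$
We integrate over $x_1$ at fixed differences $x_j-x_1$. Together with
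the prefactor $a$ this yields $n^{-1}\exp[a\sum_j(x_j-\max_lx_l)]$,
which is at most $1/n$ and tends to $1/n$. Since $\check g$ is
integrable,
$$
\lim_{a\to0}a\,\Tr A^n=\frac1n\int_\R g^n\,\frac{\dd k}{2\pi}
=\int_\R\int_{-\infty}^0(\ee ug)^n\,\dd u\,\frac{\dd k}{2\pi}.
$$
Approximating $v^{-1}\log(1+v)$ uniformly by polynomials on $[0,\sup
g]$ gives the first statement in Eq.\ \eqref{free}.

Now let $\phi(k)$ be $1$, $\cos(kr)$ or $\sin(kr)$, and set
$Z_a=a\sum_j\phi(k_j)$. For real $s$ the first statement shows that
$$
a\log\E_a\ee{sZ_a/a}=a\log\frac{\cD_a[\ee{s\phi}f]}{\cD_a[f]}
$$
tends to a differentiable function $\Lambda(s)$ with $\Lambda(0)=0$ and
$\Lambda'(0)=z:=\int\phi\log(1+f)\,\dd k/2\pi$. Given $\epsilon>0$,
choose $s>0$ with $\Lambda(\pm s)\mp sz<s\epsilon$. For small $a$ we
then have $\E_a\exp[s(|Z_a-z|-\epsilon)/a]\leq2$, so the positive part
of $|Z_a-z|-\epsilon$ has second moment at most $4a^2/s^2$. Hence
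$\E_a|Z_a-z|^2\to0$. By Eq.\ \eqref{crit} this means that
$\E_a|\eta_a(r)-\eta(r)|^2\to0$ for each $r$. The case $\phi=1$ bounds
these expectations uniformly in $r$, because $|\eta_a(r)|\leq aN$. The
second statement follows by dominated convergence.

\head{A.3 The loop gas and Eq.\ \eqref{lim2}.} For finite measures
$m,m'$ and any symmetric functions $b,b'$ with values in $[0,1]$,
\begin{equation}\label{Lip}
\begin{split}
|\cP(m,b)-\cP(m',b)|&\leq\|m-m'\|,\\
|\cP(m,b)-\cP(m,b')|&\leq\frac12\iint|b-b'|\,\dd m\,\dd m ,
\end{split}
\end{equation}
where the norm is the total variation. Indeed, interpolate linearly
between $m$ and $m'$, or between $b$ and $b'$, and differentiate the
series in Eq.\ \eqref{loop}. This singles out one loop, or one pair of
loops. The factors which couple these to the other loops lie in
$[0,1]$, so the sum over the other loops lies between $0$ and
$\ee{\cP}$. This proves Eq.\ \eqref{Lip}. The same argument shows that
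the mean number of loops is at most $\|m\|$.

Two bridges which start at a distance $r\geq1$ both stay within $r/4$
of their starting points, except with a probability that has Gaussian
decay in $r$. If they do, then $1-b\leq{\rm const.}\,\ee{-r/2}$.
Therefore
$$
c_0=\iint_{\omega(0)<0<\omega'(0)}\bigl(1-b(\omega,\omega')\bigr)\,
\dd\omega\,\dd\omega'<\infty .
$$
Let $0\leq\zeta\leq\ee\alpha$ be integrable and $y\in\R$. We replace
$b$ by $1$ for pairs of loops which start on different sides of $y$,
and we obtain from Eq.\ \eqref{Lip}
\begin{equation}\label{cut}
\bigl|\cP[\zeta]-\cP[\zeta1_{(-\infty,y)}]-\cP[\zeta1_{(y,\infty)}]\bigr|
\leq c_0\ee{2\alpha}.
\end{equation}
Thus $\cP[\ee\alpha1_{(0,L)}]\pm c_0\ee{2\alpha}$ is subadditive
(superadditive) in $L$, and it is locally bounded. By Fekete's lemma
there is a number $\varphi(\alpha)$ with
\begin{equation}\label{box}
\bigl|\cP[\ee\alpha1_{(0,L)}]-L\varphi(\alpha)\bigr|\leq c_0\ee{2\alpha}
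\qquad\mbox{for all $L>0$.}
\end{equation}
The function $\varphi$ is convex, hence continuous, and
$0\leq\varphi(\alpha)\leq(4\pi t)^{-1/2}\ee\alpha$. Dirichlet
conditions at $0$ and $L$ remove a set of loops whose measure is
bounded in $L$, which proves the statement in Remark~1.2.

We now divide the negative axis into intervals of length $a^{-1/2}$,
numbered $n=0,1,\ldots$ from the origin, and replace $\ee\alpha w_a$ by
the constant $\ee{\alpha-n\sqrt a}$ on the $n$-th interval. This
changes the function by $O(a^{-1/2})$ in $L^1$, and thus $\cP$ by
$O(a^{-1/2})$. We then split off the intervals one after the other by
Eq.\ \eqref{cut} and apply Eq.\ \eqref{box} to each. The $n$-th step
costs at most $2c_0\ee{2(\alpha-n\sqrt a)}$, and the contribution of
the remaining intervals tends to zero with their total mass. Hence
$$
a\,\cP[\ee\alpha w_a]=\sqrt a\sum_{n=0}^\infty\varphi(\alpha-n\sqrt a)
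+O(\sqrt a).
$$
This Riemann sum converges to the integral in Eq.\ \eqref{lim2}.

\head{A.4 The circle and Eq.\ \eqref{circle}.} The space of $N$
distinct unlabeled points on the circle is the quotient of
$\{x_1>\cdots>x_N>x_1-L\}$ by the powers of the map
$\tau\vx=(x_N+L,x_1,\ldots,x_{N-1})$. Let $G(\vx,\vy)$ be the Dirichlet
heat kernel at time $t$ of the operator \eqref{H} on this region. Then
$$
\Tr\ee{-tH_{N,L}}=\sum_{n\in\Z}\int_{L>x_1>\cdots>x_N>0}
G(\vx,\tau^n\vx)\,\dd\vx .
$$
We call the term with $n=0$ $Z_{N,L}$. The kernel $G$ is the product of
a free heat kernel in the variable $X/\sqrt N$ and a heat kernel in the
relative coordinates, and $\tau$ shifts $X$ by $L$. The Cauchy-Schwarz
inequality for the second factor and the invariance of $G$ under $\tau$
give $0\leq G(\vx,\tau^n\vx)\leq\ee{-n^2L^2/4tN}G(\vx,\vx)$. Therefore
\begin{equation}\label{wind}
Z_{N,L}\leq\Tr\ee{-tH_{N,L}}\leq\bigl(1+\sqrt{4\pi tN}/L\bigr)Z_{N,L}.
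\end{equation}

By the Feynman-Kac formula, $\log\sum_N\ee{\alpha N}Z_{N,L}=\cP(m,b_L)$
with $\dd m=\ee\alpha1_{(0,L)}(\omega(0))\,\dd\omega$ and
$b_L(\omega,\omega')=\prod_{n\in\Z}b(\omega,\omega'+nL)$. Since
$$
0\leq b(\omega,\omega')-b_L(\omega,\omega')\leq
\sum_{n\neq0}\bigl[1-b(\omega,\omega'+nL)\bigr],
$$
Eq.\ \eqref{Lip} shows that $\cP(m,b_L)$ differs from $\cP(m,b)$ by at
most $c_0\ee{2\alpha}$. With Eq.\ \eqref{box} we get
\begin{equation}\label{Z0}
\log\sum_{N=0}^\infty\ee{\alpha N}Z_{N,L}=L\varphi(\alpha)+O(1).
\end{equation}
The mean of $N$ in this sum is at most $\|m\|=O(L)$. The mean of the
factor in Eq.\ \eqref{wind} is thus bounded, and Eq.\ \eqref{circle}
follows.

\setcounter{equation}{0}
\renewcommand{\theequation}{B\arabic{equation}}
\section*{Appendix B: Ground state, free energy and Toda chain}

\noindent {\bf B.1 The equations at zero temperature.} As is customary
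for the XXZ chain (see \cite{DGK}, e.g.), we use the resolvent kernel
$R$ defined by $K=R+R*K$. Its Fourier transform is
$$
\frac{\kappa(|r|)}{1+\kappa(|r|)}
=\ee{-|r|/2}\,\frac{\sinh[(\lambda-1)r/2]}{\sinh(\lambda r/2)} ,
$$
so that $R$ is the convolution of
$$
\frac1{2\pi(k^2+1/4)}\qquad\mbox{and}\qquad
\frac{\sin(\pi/\lambda)}{\lambda\,[\cosh(2\pi k/\lambda)-\cos(\pi/\lambda)]}.
$$
Hence $R$ is even, non-negative and non-increasing in $|k|$, and $\int
R=1-1/\lambda$. In particular, $K=R+R*R+\cdots\geq0$.

Let $I$ be a bounded, open, symmetric subset of $\R$. We claim that an
even continuous function $\eps$ with
\begin{equation}\label{e0}
\eps=k^2-\mu-K*(1_I\eps),\qquad \eps=0\mbox{ on }\partial I,
\end{equation}
obeys
\begin{equation}\label{mono}
\eps'(k)\geq2k/\lambda\qquad\mbox{for $k>0$.}
\end{equation}
Indeed, $h=\eps-k^2+\mu$ and $h'$ are bounded, $h=R*(h-1_I\eps)$, and
$1_I\eps$ is Lipschitz continuous. Thus $h'=R*[(1-1_I)\eps'-2k]$, where
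the bracket is odd. For $k,k'>0$ the kernel
$R^-(k,k')=R(k-k')-R(k+k')$ is non-negative, and
$$
\int_0^\infty R^-(k,k')\,\dd k'\leq1-\frac1\lambda,\qquad
\int_0^\infty R^-(k,k')\,k'\,\dd k'=\Bigl(1-\frac1\lambda\Bigr)k
$$
(for the second relation, cut off the integral and use $kR(k)\to0$).
This gives
$$
\eps'(k)=\frac{2k}\lambda+\int_0^\infty R^-(k,k')\,
[1-1_I(k')]\,\eps'(k')\,\dd k' .
$$
The supremum $m$ of the negative part of $\eps'$ on $(0,\infty)$ is
finite and obeys $m\leq(1-1/\lambda)m$. So $m=0$, and Eq.\ \eqref{mono}
follows.

Next let $I=(-B,B)$. Since $\kappa\geq0$, convolution with $K$ is a
non-negative operator in $L^2(I)$. For smooth even $\phi$ the equation
$\phi_B+K*(1_I\phi_B)=\phi$ on $\R$ therefore has a unique solution,
which is smooth in $k$ and $B$. For $\phi=1/2\pi$ this solution is
$\rho_B$, and for $\phi=k^2$ we call it $\chi_B$. Eq.\ \eqref{rho} can
be rewritten as $\rho_B=1/(2\pi\lambda)+R*[(1-1_I)\rho_B]$. Iteration
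gives $\rho_B\geq1/(2\pi\lambda)$, and then Eq.\ \eqref{rho} gives
$\rho_B\leq1/2\pi$. Differentiating Eq.\ \eqref{rho} and using the
symmetry of $K$ we find
$$
\frac{\dd}{\dd B}\int_I\phi\,\rho_B\,\dd k
=2\rho_B(B)\bigl[\phi-K*(1_I\phi_B)\bigr](B)=2\rho_B(B)\phi_B(B).
$$
We define
$$
d_B=\int_I\rho_B\,\dd k,\qquad e_B=\int_Ik^2\rho_B\,\dd k,\qquad
\mu_B=\frac{\chi_B(B)}{2\pi\rho_B(B)},
$$
and we denote $B$-derivatives by dots. Then $\dot
d_B=4\pi\rho_B(B)^2>0$ and $\dot e_B=\mu_B\dot d_B$. Since
$B/(\pi\lambda)\leq d_B\leq B/\pi$, the map $B\mapsto d_B$ is a
bijection of $(0,\infty)$. This is the first statement in part (c).

The function $\eps_B=\chi_B-2\pi\mu_B\rho_B$ solves Eq.\ \eqref{e0}
with $\mu=\mu_B$. By Eq.\ \eqref{mono} it is negative on $I$, and
evaluating Eq.\ \eqref{e0} at $k=B$ gives $\mu_B\geq B^2>0$.
Differentiating Eq.\ \eqref{e0} we get
$\dot\eps_B=-2\pi\dot\mu_B\rho_B$, and differentiating $\eps_B(B)=0$
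then shows that $\dot\mu_B=\eps_B'(B)/[2\pi\rho_B(B)]>0$.

\head{B.2 Proof of part (c).} Fix $B$, let $\mu=\mu_B$, and let
$\eps^T$ be the solution of Eq.\ \eqref{YY}. It is even, by uniqueness.
Since $K\geq0$ we have $\eps^T\geq k^2-\mu$, and thus
$$
T\log\bigl(1+\ee{-\eps^T/T}\bigr)\leq\log\bigl(1+\ee{\mu-k^2}\bigr)
\qquad\mbox{for $T\leq1$.}
$$
The functions $\eps^T-k^2$ and their derivatives are therefore
uniformly bounded, and every sequence $T\to0$ has a subsequence along
which $\eps^T$ converges locally uniformly. By dominated convergence
the limit $\eps$ solves Eq.\ \eqref{e0} with $I=\{\eps<0\}$, and
$P(\mu,T)\to-\int_I\eps\,\dd k/2\pi$. The set $I$ is not empty since
$\mu>0$, and by Eq.\ \eqref{mono} it is an interval $(-B',B')$. The
condition $\eps(B')=0$ says that $\mu=\mu_{B'}$, so $B'=B$ and
$\eps=\eps_B$. We conclude that
\begin{equation}\label{P0}
P_0(\mu_B):=\lim_{T\to0}P(\mu_B,T)=\mu_Bd_B-e_B,\qquad P_0'(\mu_B)=d_B .
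\end{equation}

Let $g_L(\mu)=L^{-1}\max_N(\mu N-E_{N,L})$, and let $P_L(\mu,T)$ be the
l.h.s.\ of Eq.\ \eqref{main}. Comparing the sums over eigenvalues term
by term we find, for $T<1$,
$$
g_L(\mu)\leq P_L(\mu,T)\leq(1-T)g_L(\mu)+TP_L(\mu,1).
$$
Letting first $L\to\infty$ and then $T\to0$ gives $g_L(\mu_B)\to
P_0(\mu_B)$ for all $B>0$.

Suppose now that $N/L\to d_B$. From $E_{N,L}\geq\mu_BN-Lg_L(\mu_B)$ we
get $\liminf E_{N,L}/L\geq e_B$. For the opposite bound take $B'>B$,
and let $N'$ be a maximizer in $g_L(\mu_{B'})$. Then $N'/L$ is a
subgradient of the convex function $g_L$ at $\mu_{B'}$. By Eq.\
\eqref{P0} it follows that $N'/L\to d_{B'}>d_B$ and $E_{N',L}/L\to
e_{B'}$. Moreover, $E_{N,L}$ is non-decreasing in $N$: fix the position
of one particle and omit its kinetic energy and its interactions, all
of which are non-negative. Hence $\limsup E_{N,L}/L\leq e_{B'}$, and we
let $B'\downarrow B$. \QED

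\head{B.3 Proof of part (b).} Let
$s(d)=\inf_\alpha[\varphi(\alpha)-\alpha d]$. By Eq.\ \eqref{wind} it
suffices to show that $L^{-1}\log Z_{N,L}\to s(d)$, and the upper bound
is clear from Eq.\ \eqref{Z0}.

The function $\varphi=\cY'$ is smooth, convex and positive, and it
tends to zero as $\alpha\to-\infty$. By part (c),
$\varphi(\alpha)\geq\alpha d_B-te_B$ for all $B$. Thus $\varphi'$ takes
every positive value, and the concave function $s$ is finite and
continuous on $(0,\infty)$. Given $d'>d$, choose $\alpha$ with
$\varphi'(\alpha)=d'$. By Eq.\ \eqref{Z0} and the exponential Chebyshev
inequality, the sum in Eq.\ \eqref{Z0} concentrates on densities near
$d'$. So there are numbers $N'$ with $N'/L\to d'$ and $L^{-1}\log
Z_{N',L}\to s(d')$. Since $b_L\leq1$, we have $Z_{n+1,L}\leq
Z_{n,L}\,L/[(n+1)\sqrt{4\pi t}]$ for all $n$. It follows that
$$
\liminf L^{-1}\log Z_{N,L}\geq s(d')-{\rm const.}\,(d'-d),
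$$
with a constant depending only on $d$ and $t$. We let $d'\downarrow d$.
\QED

\head{B.4 Proof of the Corollary.} We write each loop as $\omega=\bar
x+\xi$ with $\int_0^t\xi\,\dd s=0$. Then $\dd\omega$ is $(4\pi
t)^{-1/2}\dd\bar x$ times a probability measure for $\xi$. On the
$L^2$-space of the latter, and with $p=tP$, let $\cT$ be the operator
with kernel
$$
\cT(\xi,\xi')=\int_\R\exp\Bigl(-pr-2\ee{-r}\int_0^t\ee{\xi'-\xi}\dd s\Bigr)
\dd r\;\leq\;\Gamma(p)(2t)^{-p},
$$
where the bound is Jensen's inequality. The Feynman-Kac formula gives
$$
{\rm Tr}'\,\ee{-tH_N^{\rm Toda}}
=N^{-1/2}(4\pi t)^{-(N-1)/2}\langle1,\cT^{N-1}1\rangle .
$$
For a non-negative kernel bounded by $C$ one has $\|\cT^{n+2}\|\leq
C^2\langle1,\cT^n1\rangle\leq C^2\|\cT^n\|$. Hence
$\langle1,\cT^n1\rangle^{1/n}$ tends to the spectral radius
$\varrho(\cT)$, and the limit $\mu$ is given by $\sqrt{4\pi
t}\,\ee{-t\mu}=\varrho(\cT)$. Let $\cT_M$ be defined like $\cT$, with
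the restrictions $r\geq-M$ and $\sup|\xi|,\sup|\xi'|\leq M$. Its kernel
is bounded below on the set of such loops, so that
$\varrho(\cT)\geq\varrho(\cT_M)>0$ for large $M$. As $M\to\infty$ we
have $\cT_M\to\cT$ in Hilbert-Schmidt norm, and therefore
$\varrho(\cT_M)\to\varrho(\cT)$, the spectral radius being continuous
on compact operators.

We compare this with the gas at coupling $\lambda>1$. By B.3, $\varphi$
increases strictly from $0$ to $\infty$, so there is a unique
$\mu_\lambda$ with $\varphi(t\mu_\lambda)=p$. Let $S_N$ be the integral
of $\prod_j\ee{-pr_j}\prod_{j<l}b(\omega_j,\omega_l)$ over the $\xi_j$
and over the $N-1$ distances $r_j=\bar x_j-\bar x_{j+1}>0$. By Eqs.\
\eqref{Lip} and \eqref{box}, the gas of loops with $\bar x\in(0,L)$ has
the partition function $\exp[L\varphi(\alpha)+O(1)]$. Its Laplace
transform in $L$ at the point $p$ equals
$p^{-1}+p^{-2}\sum_{N\geq1}\ee{\alpha N}(4\pi t)^{-N/2}S_N$, and it is
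finite exactly if $\varphi(\alpha)<p$. Thus
$$
\limsup_{N\to\infty}S_N^{1/N}=\sqrt{4\pi t}\,\ee{-t\mu_\lambda}.
$$
We shift all $r_j$ by $\ell=\log[\lambda(\lambda-1)]$ and use, for
$u+\ell>0$,
$$
2\lambda(\lambda-1)V_\infty(u+\ell)=2\ee{-u}(1-\ee{-u-\ell})^{-2}\geq2\ee{-u}.
$$
Under the restrictions defining $\cT_M$, neighboring loops keep a
distance of at least $\ell-3M$. The total interaction then exceeds the
Toda interaction by at most $N\epsilon$, where
$\epsilon=\epsilon(M,\lambda)\to0$ as $\lambda\to\infty$. Hence
$$
\ee{-tN\epsilon}\langle1,\cT_M^{N-1}1\rangle\leq\ee{(N-1)p\ell}S_N
\leq\langle1,\cT^{N-1}1\rangle .
$$
We take $N$-th roots and let $N$, $\lambda$ and $M$ tend to infinity,
in this order. The result is $\mu_\lambda-P\ell\to\mu$.

Let $\eps$ solve Eq.\ \eqref{YY} at $\mu_\lambda$, and set
$v=T\log(1+\ee{-\eps/T})$. Then $\int v\,\dd k=2\pi P$ and
$$
\eps=k^2-(\mu_\lambda-P\ell)+(K-\ell/2\pi)*v .
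$$
As $\lambda\to\infty$ we have $K-\ell/2\pi\to K_\infty$ pointwise, and
$|K'|\leq\pi/6$ by Eq.\ \eqref{gauss}. So $|\eps'-2k|\leq\pi^2P/3$, and
the value of $\int v\,\dd k$ keeps $\eps(0)$ bounded. A subsequence
therefore converges locally uniformly, with a uniform Gaussian bound on
$v$. Its limit is a solution as stated in the Corollary.

Finally, let $(\eps_1,\mu_1)$ and $(\eps_2,\mu_2)$ be two such
solutions, and let $v=v_1-v_2$, so that $\int v\,\dd k=0$. Then
$$
\int_\R(\eps_1-\eps_2)\,v\,\dd k=\int_\R v\,(K_\infty*v)\,\dd k
=\lim_{\lambda\to\infty}\int_\R v\,(K*v)\,\dd k\geq0 .
$$
The integrand on the left is negative wherever $\eps_1\neq\eps_2$. Thus
$\eps_1=\eps_2$ and $\mu_1=\mu_2$. \QED

\end{document}
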